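\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Spd}{\mathrm{Spd}\,}
\newcommand{\std}{\mathrm{std}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\der}{\mathrm{der}}\newcommand{\sco}{\mathrm{sc}}
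\newcommand{\BZ}{\mathbb{Z}}\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CS}{\mathcal{S}}\newcommand{\CO}{\mathcal{O}}\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fh}{\mathfrak{h}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}

\title{Distinguished representations and Lapid's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\theta$ be an involution of a connected reductive $p$-adic group $G$. We prove the conjecture of Lapid and Prasad that the $L$-packet of a $G^\theta$-distinguished irreducible representation is stable under $\pi\mapsto\pi^\vee\circ\theta$. The packets are those defined by Fargues--Scholze's parameters together with the Langlands classification. There is no restriction on $p$, on the pair $(G,\theta)$, or on the representation.
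\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Overview}
Let $G$ be a connected reductive group over a $p$-adic field $F$, $\theta$ an involution of $G$ over $F$, and $H=G^\theta$. A smooth representation $\pi$ of $G(F)$ is \emph{$H$-distinguished} if $\Hom_{H(F)}(\pi,\mathbf 1)\neq0$. The relative Langlands program \cite{sv,bzsv} expects distinction to show up as an extra symmetry of the $L$-parameter. The basic instance is the following conjecture of Lapid, which extends one of Prasad \cite{pra1}; we take its formulation from \cite{zha}.

\begin{conj}\label{conj}
If $\pi$ is irreducible and $H$-distinguished, then the $L$-packet containing $\pi$ is stable under $\pi'\mapsto\pi'^\vee\circ\theta$.
\end{conj}

Earlier results concern special pairs or special representations. For Galois and linear periods of $\GL_n$ the conjecture follows from the Gelfand--Kazhdan method \cite{fli,jr}; see \cite{almsy} for inner forms. For $(\GL_n(D),\GL_1(D)\times\GL_{n-1}(D))$ with $D$ quaternionic, it is deduced in \cite{ds} from a classification established in \cite{ch}. For tame groups and large $p$, Zhang \cite{zha} proved it for regular depth-zero and for epipelagic supercuspidal representations. Analogues over finite fields are studied in \cite{kap,dag}. Takaya and Lin \cite{tl} explained how conjectures in the categorical Langlands program would constrain the parameters of distinguished representations. The purpose of this article is to prove Conjecture \ref{conj} for all pairs and all irreducible representations.

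\subsection*{Main results}
We first say what the packets are. Fargues and Scholze \cite{fs} attach to each irreducible $\pi$ a semisimple parameter $\varphi_\pi:W_F\to{}^LG$. This does not separate $L$-packets: it takes the same value on the trivial and the Steinberg representations. So write $\pi$ as the Langlands quotient of $\Ind_P^G(\tau\otimes\xi)$, where $\tau$ is a tempered representation of a Levi factor $M$ of $P$ and $\xi\in X^*(M)_F\otimes\mathbb R$ is strictly dominant. View $\xi$ in the Lie algebra of $Z(\wh M)$, and put
$$\Phi(\pi)=\text{the $\wh G$-conjugacy class of the pair }(\varphi_\tau,\xi).$$
We call the fibres of $\Phi$ \emph{packets}.

\begin{thm}\label{thm:main}
If $\pi$ is an irreducible $H$-distinguished representation of $G(F)$, then $\Phi(\pi^\vee\circ\theta)=\Phi(\pi)$. The packet of $\pi$ is stable under $\pi'\mapsto\pi'^\vee\circ\theta$.
\end{thm}

\begin{remark}
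Theorem \ref{thm:main} is unconditional. A bounded $L$-parameter is determined by its semisimplification. Hence our packets are the $L$-packets of any local Langlands correspondence that respects temperedness and the Langlands classification and whose semisimplification is $\pi\mapsto\varphi_\pi$. We do not prove the last property for other constructions of $L$-packets; see \cite{cf} for Kaletha's. It is known for inner forms of $\GL_n$ \cite{hkw}, where the packets are singletons.
\end{remark}

\begin{cor}
Let $D$ be a central division algebra over a finite extension of $F$, and $\theta$ any $F$-involution of $\GL_n(D)$. Every irreducible distinguished representation satisfies $\pi^\vee\simeq\pi\circ\theta$.
\end{cor}

The proof has two parts. The first is geometric. Under the geometric Satake equivalence, cycles on the affine Grassmannian of $H$ give vectors in representations of $\wh G$. Theorem \ref{thm:fixed}, valid for every connected reductive subgroup $H$, says that $\varphi_\pi$ fixes these vectors up to conjugation, provided their orbit is closed. For symmetric subgroups we find enough cycles to prove Theorem \ref{thm:main} for tempered $\pi$. The cycles are elements of the Plancherel algebra of \cite[\S8]{bzsv}, which goes back to \cite{gn,bfn}, and they act on the periods considered in \cite{tl}.

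The second part separates $\varphi_\tau$ from $\xi$. When $\theta$ is quasi-split, a convexity argument shows that only open orbits can support an invariant form on a standard module. This is false for other involutions, as the trivial representation shows. The pairs that remain are of linear, unitary, orthogonal and $E_6$ type, and each needs its own argument. For linear and orthogonal groups we encode the contribution of an orbit by a lattice walk. The idea of ordering segments to control orbits comes from \cite{gmm}. For unitary groups and $E_6$ we use invariant distributions.

\subsection*{Organization of this article}
Section \ref{sec:prelim} recalls the tools and reduces the problem to simple factors. Section \ref{sec:func} contains the geometric part. Theorem \ref{thm:main} is deduced in Section \ref{subsec:main} from three propositions, whose proofs fill the rest of Section \ref{sec:dist}.

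\subsection*{Assumptions}
The field $F$ is a finite extension of $\BQ_p$, for any prime $p$. We fix $\ell\ne p$ and an isomorphism $\mathbb C\simeq\overline\BQ_\ell$, hence a square root of the order of the residue field.

\subsection*{Notation and convention}
The identity counts as an involution. We write $\fg=\fh\oplus\fp$ for the eigenspace decomposition of $\theta$. Induction and Jacquet functors are normalized. The group $\wh G$ has a fixed $W_F$-stable pinning with Borel pair $(\wh B,\wh T)$, and $2\wh\rho$ is the sum of its positive coroots. We denote by $\iota$ the pinned automorphism of $\wh G$ in the outer class of $\wh C\wh\theta$, where $\wh C$ is the Chevalley involution, and put ${}^L\iota=\iota\times\mathrm{id}_{W_F}$.

A \emph{component} of $G$ is a minimal non-trivial connected normal $\theta$-stable $F$-subgroup of $G_\der$. Over $\bar F$, a \emph{$\theta$-split Borel pair} $(B,T)$ is one such that $T$ contains a maximal $\theta$-split torus $A$ and $H^\circ B$ is open in $G$. We call $\theta$ \emph{quasi-split} if $Z_G(A)$ is a torus.

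\section{Preliminaries}\label{sec:prelim}

\subsection{Fargues--Scholze's work}
By \cite[Theorem I.9.6]{fs}, the map $\pi\mapsto\varphi_\pi$ is compatible with products, Weil restriction and parabolic induction, and $\varphi_{\pi^\vee}$ is obtained from $\varphi_\pi$ by the Chevalley involution. Moreover, if $f:G'\to G$ induces an isomorphism of adjoint groups, then every constituent of $\pi\circ f$ has parameter ${}^Lf\circ\varphi_\pi$.

If $\pi$ has Langlands data $(M,\tau,\xi)$, then $\pi^\vee\circ\theta$ has Langlands data $(\theta M,\tau^\vee\circ\theta,-\theta\xi)$. Hence
\begin{equation}\label{eq:iota}
\Phi(\pi^\vee\circ\theta)={}^L\iota\circ\Phi(\pi)
\end{equation}
for every irreducible $\pi$. So the second assertion of Theorem \ref{thm:main} follows from the first.

\subsection{Reduction to simple factors}
Put $G^\flat=G_\sco/Z(G_\sco)^\theta$ and $H^\flat=(G^\flat)^{\theta,\circ}$. The group $G^\flat$ is the direct product of its components, and its dual group is a quotient of $\wh G_\sco$.

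\begin{defn}
An irreducible representation of $G^\flat(F)$ with $\Phi=(\varphi,\xi)$ is \emph{symmetric} if there is $g\in\wh G_\sco$ such that $\Ad(g)\circ{}^L\iota$ fixes $\xi$ and fixes pointwise the inverse image of $\varphi(W_F)$ in $\wh G_\sco\rtimes W_F$.
\end{defn}

This property can be checked on each component.

\begin{lem}\label{lem:reduce}
Let $\pi$ be irreducible and $H$-distinguished. There is an irreducible $H^\flat$-distinguished representation $\pi^\flat$ of $G^\flat(F)$, whose exponent is the semisimple part of the exponent $\xi$ of $\pi$, such that Theorem \ref{thm:main} holds for $\pi$ if $\pi^\flat$ is symmetric.
\end{lem}

\begin{proof}
Embed $Z(G)$ in an induced torus $S_0$. Let $\theta$ exchange the factors of $S=S_0\times S_0$, embed $Z(G)$ in $S$ by $z\mapsto(z,\theta z)$, and put $\wt G=(G\times S)/Z(G)$ and $\wt H=\wt G^\theta$. Choose an irreducible representation $\wt\pi$ of $\wt G(F)$ whose restriction contains $\pi$. The subgroup $H(F)S^\theta(F)$ has finite index in $\wt H(F)$, and $\wt H(F)/H(F)$ is a closed subgroup of the abelian group $\wt G(F)/G(F)$. So some non-zero $H(F)$-invariant form on $\wt\pi$ transforms under $\wt H(F)$ by a character, and this character extends to $\wt G(F)/G(F)$. After a twist, $\wt\pi$ is $\wt H$-distinguished. It suffices to prove the theorem for $\wt\pi$.

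Put $G_1=G_\der S^\theta$; it contains $\wt H^\circ$. The induced torus $S^\theta\simeq S_0$ acts trivially on $\wt\pi$. Thus $\wt\pi|_{G_1(F)}$ descends to $(G_1/S^\theta)(F)$, and it is distinguished by $\wt H^\circ/S^\theta$. Pull it back along the isogeny $G^\flat\to G_1/S^\theta$, and let $\pi^\flat$ be a distinguished constituent.

The dual group of $\wt G$ has derived group $\wh G_\sco$. Its map to $\wh G_1$ has as kernel the central torus $Z_0$ dual to $\wt G/G_1$. Since $\theta$ inverts $\wt G/G_1$, the automorphism $\iota$ fixes $Z_0$ pointwise. Since $\wt\pi|_{G_1(F)}$ descends, $\Phi(\wt\pi)$ has a representative with values in $(Z_0\wh G_\sco)\rtimes W_F$, and this representative induces $\Phi(\pi^\flat)$. If $\pi^\flat$ is symmetric, it is therefore fixed by some $\Ad(g)\circ{}^L\iota$. Now apply \eqref{eq:iota}.
\end{proof}

\subsection{Offen's work}
We use the geometric lemma in the following form \cite[Theorem 4.2]{off}.

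\begin{lem}\label{lem:geom}
Let $P$ be a parabolic subgroup with Levi factor $M$, let $\sigma$ be a representation of $M(F)$ of finite length, and let $\chi$ be a character of $H(F)$. Suppose that $\Hom_{H(F)}(\Ind_P^G\sigma,\chi)\ne0$. After replacing $(\theta,\chi)$ by a $G(F)$-conjugate, $M$ contains a $\theta$-stable maximal split torus, and some irreducible subquotient $\sigma'$ of the Jacquet module of $\sigma$ along $M\cap\theta P$ satisfies
$$\Hom_{L^\theta(F)}(\sigma',\delta\chi)\neq0,\qquad L=M\cap\theta M.$$
Here $\delta=|\det\Ad|_{\fn\cap\fh}|^{1/2}\,|\det\Ad|_{\fn\cap\fp}|^{-1/2}$, where $\fn$ is the Lie algebra of the unipotent radical of $P\cap\theta P$.
\end{lem}

Root spaces that are not $\theta$-stable contribute equally to the two factors of $\delta$, so they can be ignored. The lemma applies to $H^\circ$-distinguished representations too, with $\chi$ a character of $H(F)/H^\circ(F)$.

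\subsection{The Gelfand--Kazhdan method}
Suppose that $\pi$ and $\pi^\vee$ are both $H$-distinguished. Their invariant forms give a non-zero bi-$H(F)$-invariant distribution on $G(F)$, whose convolutions with test functions on one side span a copy of $\pi$. This has two standard consequences.
\begin{enumerate}
\item[(GK1)] If an automorphism $\gamma$ fixes all bi-$H(F)$-invariant distributions, then $\pi\circ\gamma\simeq\pi$.
\item[(GK2)] If $g\mapsto\theta(g)^{-1}$ fixes all of them, then $\pi^\vee\simeq\pi\circ\theta$.
\end{enumerate}
We also use \cite[Theorem 6.13]{bz}. For an algebraic action over $F$, a symmetry that normalizes the group, has its square in the group, and preserves every orbit, fixes every invariant distribution.

\section{Functoriality}\label{sec:func}

\subsection{Period classes}
In this subsection $H$ is any connected reductive $F$-subgroup of $G$. The letter $i$ denotes the induced maps on moduli spaces.

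Let $O$ be the ring of integers in a large finite extension of $\BQ_\ell$, and let $\Lambda=O/\ell^m$. We use the objects of \cite[Chapters VI and IX]{fs}. Put $X=\mathrm{Div}^1=\Spd C/W_F$, where $C$ is the completion of $\bar F$. The Hecke stack has projections $h_1$ to $\Bun_G$ and $h_2$ to $\Bun_G\times X$. The map $h_2$ is a base change of the projection $p_G$ from the local Hecke stack to $[X/L^+G]$, whose fibre is $\Gr_G$.

A representation $V$ of ${}^LG$ over $O$, on which $W_F$ acts through a finite quotient, gives a sheaf $\CS_V$ and a functor $T_V(B)=h_{2*}(h_1^*B\otimes\CS_V)$. The same holds for several legs. We have $V=H^*(\Gr_G,\CS_V)$. The grading is given by $2\wh\rho$, and on $H^0$ the geometric action of $W_F$ is the given one. (Exchanging $h_1$ and $h_2$ twists parameters by the Chevalley involution, which affects none of our applications.)

\begin{defn}
Suppose that $2\wh\rho(-1)$ acts trivially on $V$. A \emph{period class} of $V$ is a system of morphisms $r:p_{H*}i^*\CS_V\to\Lambda$ on $[X/L^+H]$, compatible as $m$ varies. Its \emph{value} is the $W_F$-invariant linear form
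$$v:\ V\to H^0(\Gr_G,\CS_V)\to H^0(\Gr_H,i^*\CS_V)\xrightarrow{\,r\,}O.$$
\end{defn}

\begin{thm}\label{thm:fixed}
Let $v\in V^*$ be the value of a period class. Suppose that its $\wh G$-orbit is closed, and let $K$ be its stabilizer. If $\pi$ is irreducible and $H$-distinguished, then a conjugate of $\varphi_\pi$ takes values in $K\rtimes W_F$.
\end{thm}

\begin{proof}
\emph{Step 1: a module of periods.} Choose an open pro-$p$ subgroup $U$ of $G(F)$ such that an invariant form is non-zero on $\pi^U$. Let $A_m$ be the extension by zero of $\mathrm{ind}_U^{G(F)}\Lambda$ from the open substack $[*/G(F)]$ of $\Bun_G$. For a representation $V'$ of $({}^LG)^I$, the sheaf $T_{V'}A_m$ comes from an object on $\Bun_G$ with an action of $W_F^I$ \cite[Corollary IX.2.3]{fs}. Put
$$N(V')=\Big(\varprojlim_m\Hom_{\Bun_H}(i^*T_{V'}A_m,\Lambda)\Big)\otimes_O\overline\BQ_\ell.$$
Base change to a complete algebraically closed field is fully faithful \cite[Theorem 19.5]{sch}. Hence:
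\begin{enumerate}
\item[$(*)$] These Hom groups can be computed on $\Bun_H\times(\Spd C)^I$, or on its fibre over any one geometric point of $(\Spd C)^I$.
\end{enumerate}

If we forget the Weil actions, $N(V')$ is an additive contravariant functor of the restriction of $V'$ to the diagonal $\wh G$. So $N(V')=\Hom_{\wh G}(V',N)$ for a rational $\wh G$-module $N$. An element of $W_F$ acts on the first leg of $N(V_1\boxtimes V')=\Hom_{\wh G}(V',V_1^*\otimes N)$, naturally in $V'$. It thus defines an element of $\End(V_1^*)\otimes\End(N)$. The actions on different legs commute and are compatible with fusion. So these elements come from a cocycle $\varphi$ with values in a commutative subalgebra of $\End(N)$; this is the construction of \cite{lz}.

Let $\CZ$ be the affine scheme of $\wh G$-valued cocycles of the abstract group $W_F$. We have made $N$ an equivariant $\CO(\CZ)$-module. The algebra $\CO(\CZ)^{\wh G}$ acts on $N^{\wh G}=N(\mathbf1)$ by the transposes of the excursion operators.

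\emph{Step 2: the action of $r$.} Let $S$ be a small v-stack, $B$ a complex on $\Bun_G\times S$, and $f:i^*B\to\Lambda$ a morphism. Define $r*f$ on $\Bun_H\times X\times S$ as the composite
$$i^*T_VB\longrightarrow h^H_{2*}(h_1^{H*}i^*B\otimes i^*\CS_V)\xrightarrow{\,f\,}h^H_{2*}i^*\CS_V\xrightarrow{\,r\,}\Lambda.$$
The first arrow is restriction to the Hecke stack of $H$. The last uses proper base change. This gives maps $N(V')\to N(V\boxtimes V')$ that are natural in $V'$, that is, a $\wh G$-equivariant map $V\otimes N\to N$. View it as an element $y\in V^*\otimes\End(N)$. It has four properties.
\begin{enumerate}
\item The coordinates of $y$ commute with $\CO(\CZ)$. Indeed, $r*f$ is natural in $B$ and $S$.
\item We have $\varphi(w)y=y$ for $w\in W_F$. Indeed, in the new leg $r*f$ is defined over $X$.
\item The coordinates of $y$ commute with each other. Indeed, consider $r*(r*f)$ and its transform under the exchange of the two new legs. Where these legs are distinct, the two-leg local Hecke stacks are products of the one-leg stacks, and both morphisms are given by $r\boxtimes r$. No sign occurs, because $2\wh\rho(-1)$ acts trivially on $V$. By $(*)$ the two morphisms are equal.
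\item For $\alpha\in(V^{\otimes n})^{\wh G}$, the operator $\langle\alpha,y^{\otimes n}\rangle$ is the scalar $\langle\alpha,v^{\otimes n}\rangle$.
\end{enumerate}
To prove (4), note that the $n$-fold iterate of $r$ is a morphism $r^{(n)}:p_{H*}i^*\CS_{V^{\boxtimes n}}\to\Lambda$ on $[X^n/L^+H]$. Restrict it to the diagonal and compose with $\alpha$. We get an endomorphism of the constant sheaf on $[\Spd C/L^+H]$. This is a scalar, and $\langle\alpha,y^{\otimes n}\rangle$ acts by it. We may compute it at the trivial torsor. There the value of $r^{(n)}$ is a morphism of local systems on $X^n$. It equals $v^{\otimes n}$ where the legs are distinct, by the K\"unneth formula, and hence everywhere \cite[Proposition VI.9.3]{fs}. This proves (4).

\emph{Step 3: the support.} Let $\mathcal V$ be the fibre of $V^*\to V^*/\!/\wh G$ through $v$. By (1)--(4), $N$ is a module over the coordinate ring of
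$$\mathcal Y=\{(\varphi,y)\in\CZ\times\mathcal V\ |\ \varphi(w)y=y\text{ for all }w\}.$$
The only closed orbit of ${}^LG$ in $\mathcal V$ is $\wh Gv$. By Luna's slice theorem \cite{lun1} there is an ${}^LG$-equivariant morphism $\mathcal V_{\rm red}\to\wh Gv$. So, at every geometric point of $\mathcal Y$, the parameter $\varphi$ fixes a point of $\wh Gv$ and is conjugate into $K\rtimes W_F$. Let $\CZ_K\subset\CZ$ be the scheme of $K$-valued cocycles. If $z\in\CO(\CZ)^{\wh G}$ vanishes on $\CZ_K$, then $z$ is nilpotent on $\mathcal Y$, and so a power of $z$ kills $N(\mathbf1)$.

\emph{Step 4: conclusion.} An $H$-bundle that becomes trivial as a $G$-bundle is semistable. So $[*/H(F)]$ is open and closed in $i^{-1}[*/G(F)]$. Therefore $N(\mathbf 1)$ has a direct factor that contains the finitely supported functions on $H(F)\backslash G(F)/U$. On this factor $z$ acts through its image in the Hecke algebra of $U$. Each value of a convolution involves only finitely many values of the function. Thus a power of $z$ kills all functions on $H(F)\backslash G(F)/U$. Since $\pi$ is distinguished, $z(\varphi_\pi)=0$.

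By Vinberg's finiteness theorem \cite{vin}, $\CO(\CZ_K)^K$ is integral over the image of $\CO(\CZ)^{\wh G}$. So evaluation at $\varphi_\pi$ extends to a character of $\CO(\CZ_K)^K$. Characters of these invariant rings correspond bijectively to conjugacy classes of semisimple cocycles \cite[Proposition 11.7]{laf}. A semisimple cocycle in $K$ remains semisimple in $\wh G$, and the theorem follows.
\end{proof}

\subsection{Classes for symmetric subgroups}
From now on $\theta$ is an involution, and we apply Theorem \ref{thm:fixed} to $G^{\theta,\circ}$. The \emph{height} of a weight of $\wh T$ is its pairing with $\wh\rho$.

\begin{lem}\label{lem:minuscule}
Let $V_\lambda$ be a minuscule representation of $\wh G$ that has weights of height zero. Suppose that these weights, viewed as cocharacters of $T$ for a $\theta$-split Borel pair $(B,T)$, are all fixed by $\theta$. Then $V_\lambda$ has a canonical period class, defined over the field of definition of $\lambda$, whose value is non-zero exactly on the weight lines of height zero.
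\end{lem}

\begin{proof}
The Schubert variety $\Gr_G^\lambda$ is the diamond of a flag variety $Y$ of even dimension $2n$, and $\CS_{V_\lambda}=\Lambda[2n](n)$. Its intersection with the affine Grassmannian of $H^\circ$ is a disjoint union of flag varieties $Z$ of $H^\circ$. Let $h$ be the equivariant Chern class of the anticanonical bundle of $Y$, and put
$$r=\sum_{\dim Z\ge n}\int_Z h^{\dim Z-n}\cup(-).$$
The weight lines of height zero are spanned by the classes of the $n$-dimensional Schubert varieties $Y_w=\overline{Bw}$, where $w$ has height zero.

Since $H^\circ B$ is open and $Z$ is $H^\circ$-stable, $Z\cap Y_w$ is isomorphic to the intersection of $Z$ with a general translate of $Y_w$. By Kleiman's theorem it is empty or of pure dimension $\dim Z-n$. As $h$ is ample, $Z$ contributes a positive number to the value on $[Y_w]$ if the intersection is non-empty, and zero otherwise. Finally, the cocharacter $w$ factors through $H^\circ$, so the point $w$ lies on some $Z$.
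\end{proof}

\begin{prop}\label{prop:K}
Suppose that $G=G^\flat$. There is a $W_F$-stable subgroup $K$ of $\wh G_\sco$ with the following properties.
\begin{enumerate}
\item If $\pi$ is irreducible and $H^\flat$-distinguished, then after conjugation the inverse image of $\varphi_\pi(W_F)$ lies in $K\rtimes W_F$.
\item For some $s\in\wh G_\sco$, the automorphism $\Ad(s)\circ{}^L\iota$ fixes $K\rtimes W_F$ pointwise.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\wh A$ be the identity component of the fixed group of $\iota$ in the maximal torus of $\wh G_\sco$. We attach classes to the simple factors of $G$ over $\bar F$. In each case we check that the stabilizer of their values is connected reductive, with the corresponding part of $\wh A$ as a maximal torus. To a $\theta$-stable factor on which $\iota$ is trivial we attach no class.

Consider a $\theta$-stable factor on which $\iota$ is non-trivial. It is of type $A_{n-1}$ or $E_6$ with $\theta$ inner, or of type $D_n$. We use the following minuscule representations of $\wh G$.
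\begin{itemize}
\item[$A_{n-1}$:] $\wedge^2\std$ and its dual, together with $\std$ and its dual if $n$ is odd.
\item[$D_n$:] the standard representation of dimension $2n$ (for $n=4$, the one fixed by $\iota$).
\item[$E_6$:] the two representations of dimension $27$.
\end{itemize}
Their weights of height zero are, up to sign: $e_a+e_{n+1-a}$ and $e_{(n+1)/2}$; the weight $e_n$; and three weights with sum zero. Each such weight $w$ satisfies $\iota w=-w$.

For a $\theta$-split Borel pair we have $\theta=-w_L\iota$ on $X_*(T)$, where $w_L$ is the longest element of the Weyl group of $L=Z_G(A)$. So $\theta w-w=w_Lw-w$ is a combination of coroots of $L$. These are fixed by $\theta$, while $\theta w-w$ is negated by $\theta$. Hence $\theta w=w$, and Lemma \ref{lem:minuscule} applies. The stabilizers are as follows.
\begin{itemize}
\item[$A_{n-1}$:] The values are alternating forms of maximal rank on $\std$ and its dual, both adapted to the planes $\langle e_a,e_{n+1-a}\rangle$, and for odd $n$ also the middle vector and covector. Their stabilizer is a product of symplectic groups, of total rank $\lfloor n/2\rfloor$.
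\item[$D_n$:] The value is an anisotropic vector, with stabilizer $\Spin_{2n-1}$.
\item[$E_6$:] The cubic form is non-zero on the first value, whose stabilizer is therefore $F_4$. The second value is a diagonal element of the exceptional Jordan algebra. The common stabilizer is $\Spin_8$, $\Spin_9$ or $F_4$.
\end{itemize}

Next consider two factors exchanged by $\theta$, and identify both with $G_1$ by means of $\theta$. The fixed group is the diagonal adjoint group. For a representation $V_\lambda$ of the simply connected dual group $\wh G_1$, the restriction of $\CS_\lambda\boxtimes\mathbb D\CS_\lambda$ to the diagonal is $\CS_\lambda\otimes\mathbb D\CS_\lambda$. Evaluation, followed by the trace map, is a period class. Its value is the Poincar\'e pairing on $V_\lambda\otimes V_\lambda$. We let $\lambda$ run over a finite set, stable under diagram automorphisms, for which $\bigoplus V_\lambda$ is faithful.

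Verdier duality is a tensor functor compatible with the fibre functor \cite[Corollary VI.9.5]{fs}. So the common stabilizer of the pairings is the graph of an automorphism of $\wh G_1$ that takes each $V_\lambda$ to its dual. This automorphism fixes $2\wh\rho$, because the pairings have degree zero. It therefore acts on the maximal torus as $-w_0$, and the graph has the required maximal torus.

All these classes are defined over a finite Galois extension $F'/F$. Push their sum forward along $\mathrm{Div}^1_{F'}\to\mathrm{Div}^1_F$. We get a period class over $F$ whose value $v$ consists of multiples of the values above. Its stabilizer $K\subset\wh G_\sco$ is connected reductive with maximal torus $\wh A$.

Over $\bar F$ there is a Chevalley involution of $G$ that commutes with $\theta$. Its product with $\theta$ preserves $H^\flat$ and induces $\iota$ on the dual group. By transport of structure, $\iota$ permutes our values up to scalars. Thus $K$ is $\iota$-stable. Moreover, the weights occurring in $v$ are trivial on $\wh A$ and are permuted by $\iota$, so they form a set stable under $-1$. Hence $\wh Tv$ is closed. The torus $\wh A$ fixes $v$ and contains the regular cocharacter $2\wh\rho$, so its normalizer has the maximal torus as identity component. Luna's criterion \cite{lun2} shows that $\wh Gv$ is closed. Theorem \ref{thm:fixed} now gives (1).

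As $\iota$ is trivial on $\wh A$, it acts by a sign $\epsilon_a$ on the root space of each simple root $a$ of $K$. The group $W_F$ permutes these roots and commutes with $\iota$. So there is a $W_F$-invariant $y\in X_*(\wh A)\otimes\BQ$ with $\langle a,y\rangle\in\BZ$ and $(-1)^{\langle a,y\rangle}=\epsilon_a$ for all $a$. The element $s=\exp(\pi\sqrt{-1}\,y)$ satisfies (2).
\end{proof}

\subsection{Consequences}
Proposition \ref{prop:K} and Lemma \ref{lem:reduce} give the following.

\begin{cor}\label{cor:tempered}
Irreducible tempered $H^\flat$-distinguished representations of $G^\flat(F)$ are symmetric. Theorem \ref{thm:main} holds for tempered representations.
\end{cor}

We need one more consequence. Let $\mathsf V$ be a quadratic space over $F$, or a skew-hermitian space over a quaternion division algebra, such that the connected isometry group $G(\mathsf V)$ is a form of $\SO_{2n}$. An involution $\theta=\Ad(J)$ will be called
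\begin{enumerate}
\item[(I)] \emph{of type} I if $J$ is an isometry with $J^2=1$ whose eigenspaces have absolute dimensions $m_+>m_-$;
\item[(II)] \emph{of type} II if $J$ is skew-adjoint, $J^2\in F^\times$, and $n$ is odd.
\end{enumerate}
Let $\std$ be the representation of the $L$-group through $\mathrm O_{2n}$ in which $W_F$ acts by the pinned reflection or trivially.

\begin{cor}\label{cor:vector}
If $\theta$ is of type {\rm I} or {\rm II} and $\pi$ is irreducible and $H^\circ$-distinguished, then $\std\circ\varphi_\pi$ contains the trivial representation.
\end{cor}

\begin{proof}
For $n=1$ the representation $\pi$ is trivial. For $n\geq2$, the weights $\pm e_n$ are $\theta$-fixed for a $\theta$-split Borel pair in both types. Lemma \ref{lem:minuscule} gives an anisotropic vector, and Theorem \ref{thm:fixed} applies.
\end{proof}

\section{Distinction of non-tempered representations}\label{sec:dist}

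\subsection{Main results}\label{subsec:main}
For a $\theta$-fixed real cocharacter $y$ of a split torus, put
$$f(y)=\tfrac12\,\tr\big(\theta\circ\ad(y)\ \big|\ \fg_{y>0}\big),$$
where $\fg_{y>0}$ is the sum of the positive eigenspaces of $\ad(y)$. Call a component \emph{tempered} if $f\leq0$ on it for every $G(F)$-conjugate of $\theta$.

By \cite[\S1]{bk}, $f\le0$ whenever generic elements of $\fp$ have abelian centralizer in $\fh$. So components on which $\theta$ is quasi-split are tempered. This includes all those on which $\theta$ exchanges two simple factors over $\bar F$. The pair $(\GL_{2m+1}(D),\GL_{m+1}(D)\times\GL_m(D))$ is also tempered, since its function $f$ is a positive multiple of the one for $D=F$.

\begin{prop}\label{prop:convex}
Suppose that Theorem \ref{thm:main} holds for all groups of smaller semisimple rank than $G$. Then it holds for $\pi$ if the exponent $\xi$ is non-zero on some tempered component.
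\end{prop}

\begin{prop}\label{prop:selfdual}
An irreducible $H$-distinguished representation $\pi$ is self-dual in each of the following cases.
\begin{enumerate}
\item $G=\GL_n(D)$ and $H=\GL_{m_+}(D)\times\GL_{m_-}(D)$, with $m_+-m_-\ge2$.
\item $G$ is the projective unitary group of a hermitian space, and $H$ is the centralizer of a self-adjoint involution with eigenspaces of different dimensions.
\item $G$ is adjoint of type $E_6$, $H$ has derived group of type $D_5$, and $\pi$ is not tempered.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:orth}
Let $G=G(\mathsf V)$. Let $\theta$ be of type {\rm I} with $(m_+-m_-)/2$ odd, or of type {\rm II}. If $\pi$ is irreducible and $H^\circ$-distinguished, with $\Phi(\pi)=(\varphi,\xi)$, then $\std$ contains an anisotropic vector that is fixed by $\varphi(W_F)$ and killed by $\xi$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
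We use induction on the semisimple rank. By Proposition \ref{prop:convex} we may assume that $\xi$ vanishes on all tempered components. By Lemma \ref{lem:reduce} it suffices to show that each tensor factor of $\pi^\flat$ is symmetric. So let $G$ be a component of $G^\flat$, and rename the factor $\pi$.

If $\pi$ is tempered, apply Corollary \ref{cor:tempered}. Otherwise the component is not tempered, so $\theta$ preserves each simple factor over $\bar F$ and is not quasi-split. By Weil restriction and Shapiro's lemma we may assume that $G$ is absolutely simple. If $\iota=1$ there is nothing to prove.

Suppose that $\iota\ne1$ and $G$ has type $A$ or $E_6$. Then $\theta$ is inner, $G$ is adjoint and $\wh G=\wh G_\sco$. By \eqref{eq:iota} it suffices to show that $\pi\simeq\pi^\vee$. This is clear if $\theta=1$. In type $A$ the two eigenspaces of $\theta$ have different dimensions, so they are rational, and we are in case (1) or (2) of Proposition \ref{prop:selfdual}. In type $E_6$ the only other inner involution that is not quasi-split is that of case (3).

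Suppose finally that $\iota\neq1$ and $G$ has type $D_n$. The Chevalley involution is outer exactly when $n$ is odd. An isometry with eigenspaces of dimensions $m_\pm$ is outer exactly when $m_-$ is odd, and a skew-adjoint $J$ is inner. So $G$ is $G(\mathsf V)$ or its adjoint group, with $\theta$ as in Proposition \ref{prop:orth}. Apply that proposition to a distinguished constituent of the pull-back of $\pi$. After conjugation the resulting vector is the one in the proof of Proposition \ref{prop:K}. So $\Phi(\pi)$ factors through $K\rtimes W_F$ with $K=\Spin_{2n-1}$, and $\pi$ is symmetric by part (2) of that proposition.
\end{proof}

\subsection{Tempered components}
\begin{proof}[Proof of Proposition \ref{prop:convex}]
Let $\xi_1\ne0$ be the part of $\xi$ along the tempered components, and let $P'=M'U'$ be the parabolic subgroup defined by $\xi_1$. Then $\pi$ is a quotient of $\Ind_{P'}^G\pi'$, where $\pi'$ is the irreducible representation of $M'(F)$ with the same Langlands data $(M,\tau,\xi)$.

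Apply Lemma \ref{lem:geom}; conjugating $\theta$ does not change the class of $\pi\circ\theta$. Identify real characters and cocharacters of the $\theta$-stable maximal split torus by an inner product invariant under $\theta$ and the Weyl group.

Along the tempered components, $\pi'$ is the twist of a tempered representation by $\xi_1$. By Casselman's criterion, the real central exponent of $\sigma'$ along these components is $\xi_1+\eta$. Here $\eta$ is a non-negative combination of the roots in $M'\cap\theta U'$, restricted to the split centre of $L$. Thus $\langle\xi_1,\eta\rangle=0$ and $\langle\theta\xi_1,\eta\rangle\ge0$. For $y=\xi_1+\theta\xi_1$ we obtain
$$\tfrac12|y|^2=\langle y,\xi_1\rangle\le\langle y,\xi_1+\eta\rangle=\tfrac12\,\tr(\theta\circ\ad(y)\,|\,\fn).$$
The last equality holds because the central character of $\sigma'$ agrees with $\delta$ on the $\theta$-fixed split centre of $L$.

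The space $\fg_{y>0}$ is the sum of $\fn$ and of root spaces on which $\xi_1$ and $\theta\xi_1$ have opposite signs. None of the latter is $\theta$-stable, so they do not contribute to the trace. The right side is therefore $f(y)\le0$, and $y=0$.

It follows that $\theta P'$ is opposite to $P'$, that $L=M'$, and that $\delta=1$. So $\pi'$ is $M'^\theta$-distinguished. By hypothesis $(M,\tau,\xi)$ and $(\theta M,\tau^\vee\circ\theta,-\theta\xi)$ have the same parameter in ${}^LM'$. They are also the Langlands data of $\pi$ and $\pi^\vee\circ\theta$.
\end{proof}

\subsection{Linear groups}\label{subsec:linear}
Let $D$ be a central division algebra of degree $d$ over $F$, and put $\nu=|\mathrm{Nrd}|^d$. For a segment $\Delta$ of cuspidal representations, let $\delta(\Delta)$ be the essentially square-integrable representation and $Z(\Delta)$ the Zelevinsky representation attached to it \cite{tad,ms}. We order the elements of a segment by their real exponents, and speak of its \emph{bottom} and \emph{top}. We write $[x,y]$ for $\{\nu^x,\nu^{x+1},\dots,\nu^y\}$, where $\nu$ is taken on $D^\times$. The Jacquet modules of $\delta(\Delta)$ cut $\Delta$ into consecutive pieces starting from the top, and those of $Z(\Delta)$ start from the bottom.

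\subsubsection{Walks}
Say that a representation of $\GL_n(D)$ has \emph{type $(u,u')$} if it has a non-zero linear form that transforms under $\GL_a(D)\times\GL_b(D)$ by $\nu^t\otimes\nu^{-t}$, where
$$a+b=n,\qquad a-b=u-u',\qquad t=(u+u')/2.$$
For a product of \emph{blocks} $\sigma_1\times\dots\times\sigma_k$ of type $(u,u')$, Lemma \ref{lem:geom} gives the following. There are numbers $u=u_0,\dots,u_k=u'$ and irreducible subquotients $\sigma_{i1}\otimes\dots\otimes\sigma_{ik}$ of Jacquet modules of the $\sigma_i$ such that
\begin{equation}\label{eq:walk}
\sigma_{ji}\simeq\sigma_{ij}^\vee\quad(i\ne j),\qquad\sigma_{ii}\text{ has type }(u_{i-1},u_i).
\end{equation}
Indeed, the $\theta$-stable root spaces in $\fn$ are those joining two diagonal pieces. If $s_i=u_{i-1}-u_i$ is the signature of the $i$-th diagonal piece, they add $\frac12(\sum_{j>i}s_j-\sum_{j<i}s_j)$ to $t$ on that piece. The sum is $(u_{i-1}+u_i)/2$.

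\begin{lem}\label{lem:cusp}
Let $\rho$ be a cuspidal representation of $\GL_n(D)$ of type $(u,u')$. If $n>1$, then $u=u'$ and $\rho$ is self-dual. If $n=1$, then either $u'=u-1$ and $\rho=\nu^{u-1/2}$, or $u'=u+1$ and $\rho=\nu^{-u-1/2}$.
\end{lem}

\begin{proof}
The case $n=1$ is the definition. Let $n>1$ and suppose that $a>b$. Then $b>0$, since $\rho$ is not a character. The group $\GL_a(D)\times\GL_b(D)$ has finitely many orbits on the characters of the unipotent radical $\Hom(D^b,D^a)$. Hence some twisted Jacquet module of $\rho$, for a character $\psi$ of this radical, has a non-zero form that transforms by a positive character under the stabilizer of $\psi$.

The character $\psi$ is given by a map $D^a\to D^b$, whose kernel $W$ is non-zero. The group $\Hom(D^n/W,W)$ is generated by elements of the stabilizer and elements of $\ker\psi$. So it fixes the form, which contradicts cuspidality. The case $a<b$ is symmetric. Thus $a=b$.

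The character $\nu^t\otimes\nu^{-t}$ is now trivial on every subgroup that is compact modulo the centre of $\GL_n(D)$. Since $\rho$ is compactly induced from such a subgroup \cite{ss}, Mackey theory shows that $\rho$ is distinguished. By Corollary \ref{cor:tempered}, $\varphi_\rho=\varphi_{\rho^\vee}$. By \cite[Theorem 1.0.3]{hkw}, $\rho\simeq\rho^\vee$.
\end{proof}

Suppose that all blocks are of the form $\delta(\Delta)$, or all of the form $Z(\Delta)$. A diagonal piece is a quotient of the product of its cuspidal elements, taken in increasing order for $\delta$ and in decreasing order for $Z$. Apply \eqref{eq:walk} to this product and use Lemma \ref{lem:cusp}. We obtain the following picture.
\begin{itemize}
\item Each element of each segment either is a \emph{step}, or is \emph{paired} with an element isomorphic to its contragredient, possibly itself.
\item The steps lie in the diagonal pieces. Taken in order, they form a walk from $u$ to $u'$. A step from $v$ to $v-1$ has exponent $v-\frac12$, and a step from $v$ to $v+1$ has exponent $-v-\frac12$.
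\item Within one piece $\delta(\Delta)$, the exponents of successive steps increase.
\item Let $j(\rho)$ be the index of the block containing the partner of $\rho$, or its own block if $\rho$ is a step. Then $j$ is weakly increasing along each segment, read in the direction in which it is cut.
\end{itemize}

\subsubsection{Proof of Proposition \ref{prop:selfdual}(1)}
Put $u_0=(m_+-m_-)/2\ge1$ and $c=u_0-\frac12>0$. Then $\pi$ has type $(u_0,-u_0)$, and all steps lie on the line $\{\nu^x\,|\,x\in c+\BZ\}$. The exponents of a walk from $u_0$ to $-u_0$ form a symmetric multiset. So the cuspidal support of $\pi$ is self-dual. Let $b$ be the largest exponent in it on this line. We use induction on $n$.

\emph{The case $b>c$.} Let $\fm$ be the Langlands multisegment of $\pi$. Let $\fm_+$ consist of its segments with top $\nu^b$, and let $\fm_-$ consist of the other segments with bottom $\nu^{-b}$. Let $\pi'$ be the Langlands quotient attached to the rest of $\fm$; its support contains neither $\nu^b$ nor $\nu^{-b}$. Then $\pi$ is a quotient of the product of the following blocks: first the $\delta(\Delta)$ with $\Delta\in\fm_+$, then $\pi'$, then the $\delta(\Delta)$ with $\Delta\in\fm_-$ in order of decreasing top. Apply \eqref{eq:walk} and consider the first segment $\Delta_1$.

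Suppose that $\sigma_{11}$ is not empty, so that it contains $\nu^b$. Its steps start from $u_0$ and have increasing exponents. The only possibilities for these exponents are
$$\varnothing,\qquad\{c\},\qquad\{-c-1\},\qquad\{-c-1,c+1\}.$$
The other elements of the piece form a symmetric set. In the second and third cases $b$ is not a step, so the piece is $[-b,b]$. But removing one non-zero exponent from $[-b,b]$ destroys its symmetry, so these cases do not occur. In the other two cases $\sigma_{11}$ is all of $\Delta_1=[-b,b]$, and $u_1=u_0$.

Suppose instead that $\nu^b$ lies in $\sigma_{1j}$ with $j>1$. Then $\sigma_{j1}$ contains $\nu^{-b}$, so the $j$-th block is a segment $\Delta_j=[-b,y]$. Its first piece $\sigma_{j1}$ contains its bottom, hence is all of $\Delta_j$. If $\Delta_1$ had a further piece, then $y<b$ and $\Delta_j\in\fm_-$, and a block after $\Delta_j$ would contain $\nu^{y+1}$. This contradicts the order on $\fm_-$. So $\Delta_1=\Delta_j^\vee$, and these two blocks are paired entirely with each other.

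In both situations we delete the blocks involved, and \eqref{eq:walk} still holds for the remaining ones. We repeat this until $\fm_+$ is exhausted. Then $\fm_-$ is exhausted too, since the support is self-dual. Thus $\fm_++\fm_-$ is self-dual and $\pi'$ has type $(u_0,-u_0)$. By induction $\pi'$ is self-dual, and so is $\pi$.

\emph{The case $b\le c$.} We switch to the Zelevinsky classification. The representation $\pi$ is the unique irreducible quotient of $Z(\Delta_1)\times\dots\times Z(\Delta_k)$. We order the segments by increasing real exponent of the bottom, with longer segments first in case of a tie. Call a block \emph{full} if it equals $[-c,c]$. The full blocks come first among those on our line.

All steps have exponent at most $c$ in absolute value, so the walk stays in the interval from $-u_0$ to $u_0$. A step has exponent $c$ exactly when it leaves an endpoint of this interval. It has exponent $-c$ exactly when it arrives at an endpoint.

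We claim that full blocks are paired only with full blocks. Suppose that the bottom of a full block were paired with an element of a non-full block $\Delta_j$. Then $\Delta_j$ contains $\nu^c$. By monotonicity, the top of the full block is paired with an element $\nu^{-c}$ of a block $\Delta_{j'}$ with $j'\geq j$. So $\Delta_j$ has bottom $\nu^{-c}$ as well, and is full. This is a contradiction.

Let $s_\pm$ be the number of steps of exponent $\pm c$ in full blocks. By what we just proved, exactly $s_--s_+$ tops of full blocks are paired with non-full blocks. On the other hand, $s_+-s_-$ is $0$ if the walk is at an endpoint after the full blocks, and $1$ otherwise. So $s_+=s_-$. The walk is then at an endpoint, and no top of a full block is paired with a non-full block. The claim follows by monotonicity.

The non-full blocks contain no steps. Otherwise the first such step has exponent $c$ and the last has exponent $-c$. But a non-full block containing $\nu^c$ comes strictly after every block containing $\nu^{-c}$.

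Now fix a segment $\Delta$ with bottom $\rho$ and top $\rho'$. Take a non-full block containing $\Delta$, and let $j\le j'$ be the indices of the blocks containing the partners of $\rho$ and $\rho'$. The bottom of $\Delta_j$ is at most that of $\Delta_{j'}$, hence at most $\rho'^\vee$. Since $\Delta_j$ also contains $\rho^\vee$, it contains $\Delta^\vee$. Distinct blocks give distinct indices $j$. So at least as many non-full blocks contain $\Delta^\vee$ as contain $\Delta$, and by symmetry the two numbers are equal. These numbers determine a multisegment. Hence the multisegment of $\pi$ is self-dual, and so is $\pi$.\qed

\subsection{Orthogonal groups}
\begin{proof}[Proof of Proposition \ref{prop:orth}]
The representation $\pi$ is a quotient of
$$\delta(\Delta_1)\times\dots\times\delta(\Delta_k)\rtimes\tau_0,$$
where the $\delta(\Delta_i)$ have positive central exponent and $\tau_0$ is a tempered representation of some $G(\mathsf V_0)$. We order the segments by decreasing real exponent of the bottom, with shorter segments first in case of a tie. This changes the standard order only by exchanging unlinked segments. It suffices to show that $\std\circ\varphi_{\tau_0}$ contains the trivial representation, since the invariants in a semisimple orthogonal representation form a non-degenerate subspace.

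Apply Lemma \ref{lem:geom}. The Levi subgroups $M$ and $\theta M$ give a bigrading $\mathsf V=\bigoplus\mathsf V_{ij}$. The indices run through $1,\dots,k,0,-k,\dots,-1$ in this order. We have $J\mathsf V_{ij}=\mathsf V_{ji}$, and $\mathsf V_{-i,-j}$ is dual to $\mathsf V_{ij}$. The block $\delta(\Delta_i)$ is cut into pieces $\sigma_{ij}$ on the groups $\GL(\mathsf V_{ij})$, with $j$ in the above order.

There is also a representation $\sigma_0$ of $G(\mathsf V_{00})$ that occurs in a Jacquet module of $\tau_0$. It has a form transforming by $\delta$ under $G(\mathsf V_{00})^{\theta,\circ}$. By Corollary \ref{cor:vector} and the compatibility with parabolic induction, it suffices to prove:
\begin{enumerate}
\item[$(\dagger)$] $\theta$ has type I or II on $\mathsf V_{00}\neq0$, and $\delta$ is trivial on $G(\mathsf V_{00})^{\theta,\circ}(F)$.
\end{enumerate}
Let $2n_0$ be the absolute dimension of $\mathsf V_{00}$. In type I the condition on $\delta$ is automatic, because each eigenspace of $J$ is self-dual. In type II it is automatic if $J^2$ is not a square, because the fixed group is then a unitary group.

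\emph{Cases settled by parity.} Let $\mathsf V$ be quaternionic. Then $n$ is odd and every $\mathsf V_{ij}$ has even absolute dimension, so $n_0$ is odd. In type I the two eigenspaces of $J$ on $\mathsf V_{00}$ have even absolute dimensions with sum $2n_0$, so these dimensions differ. In type II, $J^2$ is not a square since $n$ is odd. Thus $(\dagger)$ holds.

Let $\mathsf V$ be quadratic and $\theta$ of type II. The spaces $\mathsf V_{ij}$ and $\mathsf V_{ji}$ have the same dimension, and $\mathsf V_{i,-i}$ carries the symplectic form $\langle v,Jw\rangle$. Hence
\begin{equation}\label{eq:parity}
n_0\equiv n+\textstyle\sum_{i\ge1}\dim\mathsf V_{ii}\pmod2.
\end{equation}
If $J^2$ is not a square, each $\mathsf V_{ii}$ has even dimension and $(\dagger)$ follows.

\emph{The walk.} It remains to treat quadratic $\mathsf V$ with $J^2=1$. Put $\epsilon=1$ in type I and $\epsilon=-1$ in type II, so that $\theta$ acts on $\fg=\wedge^2\mathsf V$ as $\epsilon\wedge^2J$. Let $s_i$ be the signature of $J$ on $\mathsf V_{ii}$; then $s_{-i}=\epsilon s_i$.

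The $\theta$-stable root spaces are the $\mathsf V_{ii}\otimes\mathsf V_{ll}$, the $\wedge^2\mathsf V_{ii}$ and the $\mathsf V_{ij}\otimes\mathsf V_{ji}$. Put $u_0=(m_+-m_-)/2$ in type I and $u_0=0$ in type II, and set $u_i=u_{i-1}-s_i$. Summing over these root spaces gives the following values of $\delta$, for $i,j\geq1$ and $i\neq j$:
$$\nu^{-\epsilon}\ \text{ on }\ \GL(\mathsf V_{ij})\simeq\GL(\mathsf V_{ji}),\qquad
\nu^{\pm(u_{i-1}+u_i)/2-\epsilon/2}\ \text{ on }\ \GL(\mathsf V_{ii}^\pm).$$
In type I the signature on $\mathsf V_{00}$ is $2u_k$. In type II, $\delta$ is trivial on $G(\mathsf V_{00})^\theta(F)$ if $u_k=0$.

Now twist every segment by $\nu^{\epsilon/2}$. Then \eqref{eq:walk} holds for $1\le i,j\le k$, and the picture of Section \ref{subsec:linear} applies to the pieces with these indices. The other pieces of a block lie below them. The exponents $y_-$ and $y_+$ of the bottom and top of each block satisfy $y_-+y_+>\epsilon$. Every step leaving $0$ has exponent $-\frac12$.

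\emph{Type} I. We show that the walk never reaches $0$; then $u_k>0$ and $(\dagger)$ holds. Its first arrival at $0$ would be a step of exponent $\frac12$, in some block $\Delta_i=[y_-,y_+]$. Then $y_+>\frac12$ and $-y_+<y_-$. By our order, no block of index at most $i$ contains $\nu^{-y_+}$. But the top of $\Delta_i$ lies in a piece $\sigma_{ij}$ with $j\le i$. So the top is a step in $\sigma_{ii}$, and it comes after the step $\frac12$. The step that leaves $0$ therefore lies in the same piece. It has exponent $-\frac12$, whereas exponents must increase. This is a contradiction.

\emph{Type} II. We show that all $u_i$ vanish; then $(\dagger)$ follows from \eqref{eq:parity}. In a diagonal piece that starts at $0$, the possible sets of steps are $\varnothing$, $\{-\frac12\}$ and $\{-\frac12,\frac12\}$. In the first and last cases the piece has type $(0,0)$ and symmetric support, and we regard all its elements as paired within it.

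Suppose that $i$ is minimal with $u_i\ne0$. Then $\sigma_{ii}$ has the single step $-\frac12$ and is otherwise symmetric, so $\sigma_{ii}=\nu^{-1/2}$. On this line the inequality $y_-+y_+>-1$ means $y_-+y_+\geq0$. So the top $\nu^y$ of $\Delta_i$ has $y\ge\frac12$, and it is paired with an element $\nu^{-y}$ of an earlier block. By our order, this forces $\Delta_i=[-y,y]$. It also shows that every block of index at most $i$ that contains $\nu^{-y}$ equals $[-y,y]$.

Let $\mathcal B$ be the set of $j<i$ such that $\Delta_j=[-y,y]$ and the bottom of $\Delta_j$ has its partner in a block of index at most $i$. For $j\in\mathcal B\cup\{i\}$, monotonicity shows that the top of $\Delta_j$ is paired with the bottom of a block $\Delta_{j'}=[-y,y]$ with $j'\le i$. We have $j'\ne i$, because the bottom of $\Delta_i$ is a step or lies below $\sigma_{ii}$. So $j\mapsto j'$ is an injection from $\mathcal B\cup\{i\}$ to $\mathcal B$, which is impossible.
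\end{proof}

\subsection{Unitary groups}
Let $\mathsf V$ be a hermitian space for a quadratic extension $E/F$. The next lemma is a variant of the conjugacy theorem in \cite[Chapter 4]{mvw}.

\begin{lem}\label{lem:unitary}
Any two self-adjoint involutions $z_1,z_2$ of $\mathsf V$ preserve an $F$-structure on which the hermitian form is $F$-valued.
\end{lem}

\begin{proof}
The operator $c=z_1z_2+z_2z_1$ is self-adjoint and commutes with $z_1$ and $z_2$. Its characteristic polynomial lies in $F[X]$. After an orthogonal decomposition we may assume that this polynomial is a power of an irreducible $g\in F[X]$.

Suppose that $g\ne X\pm2$. The self-adjoint operator $u=z_2-cz_1/2$ anticommutes with $z_1$, and $u^2=1-c^2/4$ is invertible. So $u$ exchanges the two eigenspaces of $z_1$. The $(+1)$-eigenspace is an orthogonal sum of non-degenerate cyclic modules $E[c]v$. The numbers $\langle c^av,c^bv\rangle=\langle c^{a+b}v,v\rangle$ lie in $F$. Hence $\bigoplus_v(F[c]v\oplus uF[c]v)$ is the required structure.

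Suppose that $g=X\pm2$. Then $z_1z_2=\pm\exp(e)$, where $e$ is nilpotent, skew-adjoint and anticommutes with $z_1$. Complete $e$ to an $\mathfrak{sl}_2$-triple whose neutral element commutes with $z_1$. Then $\mathsf V=\bigoplus U_k\otimes S_k$, where $S_k$ is the $k$-dimensional representation over $F$ with its invariant form. On this summand $z_1=\epsilon_k\otimes\mathrm{diag}(1,-1,1,\dots)$. For odd $k$, the involution $\epsilon_k$ is an isometry of the hermitian space $U_k$, and we take an orthogonal basis of eigenvectors. For even $k$, the eigenspaces of $\epsilon_k$ are dual isotropic subspaces of the skew-hermitian space $U_k$, and we take dual bases. These bases give the required structure.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:selfdual}(2)]
Let $\theta=\Ad(z)$. Choose an antilinear involutive isometry $h$ that commutes with $z$, and put $\gamma=\Ad(h)$. We have $\pi\circ\gamma\simeq\pi^\vee$, by the theorem of \cite{mvw} for similitude groups \cite{rv}. In particular $\pi^\vee$ is distinguished.

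For $g\in G(F)$, Lemma \ref{lem:unitary} gives an antilinear isometry $k$ that commutes with $z$ and with $gzg^{-1}$. The unitary element $hk$ centralizes $z$ and conjugates $gzg^{-1}$ to $\gamma(g)z\gamma(g)^{-1}$. So $\gamma$ preserves every double coset of $H(F)$, and hence fixes every bi-invariant distribution. By (GK1), $\pi\simeq\pi\circ\gamma\simeq\pi^\vee$.
\end{proof}

\subsection{The exceptional pair}
Let $(G,H)$ be as in Proposition \ref{prop:selfdual}(3). Since $\theta$ is inner, that case follows from (GK2) and the two lemmas below. The complex form of this pair is studied in \cite{lxy}.

We use Bourbaki's numbering. Over $\bar F$ we have $\theta=\Ad(\omega_1^\vee(-1))$, and $H$ is a Levi subgroup. Pairing with
$$3\omega_1=4\alpha_1+3\alpha_2+5\alpha_3+6\alpha_4+4\alpha_5+2\alpha_6$$
identifies $\pi_1(H)$ with $\BZ$. Let $\beta_1$ be the highest root and $\beta_2=\alpha_1+\alpha_3+\alpha_4+\alpha_5+\alpha_6$. These roots are strongly orthogonal, and the product of their groups $\SL_2$ contains a maximal $\theta$-split torus $A$.

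The group $G$ is quasi-split. This holds for all outer forms of $E_6$ over $F$. If $G$ is an inner form, the centre of $H$ is split, so $G$ has a parabolic subgroup of type $D_5$ and is split.

\begin{lem}\label{lem:dual}
If $\pi$ is irreducible, non-tempered and $H$-distinguished, then $\pi^\vee$ is $H$-distinguished.
\end{lem}

\begin{proof}
We use a dualizing involution, in the manner of \cite{pra2}. Fix a pinning over $F$. Let $C$ be the pinned opposition involution composed with $\Ad(\rho^\vee(-1))$. Then $-C$ fixes the Kostant slice pointwise.

Let $T$ be a maximal $F$-torus contained in a proper Levi subgroup $M$, and let $Y\in\mathrm{Lie}\,T$ be regular. Let $u\in H^1(F,T)$ be the position of $Y$ relative to the stably conjugate element of the Kostant slice. The position of $-C(Y)$ is $u^{-1}$.

We claim that $u^2=1$. The class $u$ is trivial in $H^1(F,G)$, hence in $H^1(F,M)$. The centre of $M$ is an induced torus, so $H^1(F,T)$ injects into $H^1(F,T/Z(M))$. The image of $u$ comes from the inverse image of $T$ in $M_\sco$. The map $M_\sco\to M/Z(M)$ factors through a product of Weil restrictions of general linear, unitary and special orthogonal groups. For a maximal torus of such a group, $H^1$ is killed by $2$. This proves the claim.

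So $-C(Y)$ is $G(F)$-conjugate to $Y$. It follows that $C(t)$ is $G(F)$-conjugate to $t^{-1}$ for every $t\in T(F)$. The standard module $I$ of $\pi$ is properly induced, so its character vanishes on regular elliptic elements. Hence $I\circ C$ and $I^\vee$ have the same character. They have the characters of the standard modules of $\pi\circ C$ and $\pi^\vee$ respectively. Such characters are linearly independent, so $\pi\circ C\simeq\pi^\vee$.

Finally, $H^1(F,H)$ has at most two elements, because $\pi_1(H)\simeq\BZ$. So there are at most two $G(F)$-classes of involutions of our type. One of them contains $\Ad(\beta_1^\vee(-1)\beta_2^\vee(-1))$, which commutes with $C$. Hence $C$ preserves each class, and $\pi\circ C$ is $H$-distinguished.
\end{proof}

\begin{lem}\label{lem:GK}
The map $\varsigma(g)=\theta(g)^{-1}$ fixes every bi-$H(F)$-invariant distribution on $G(F)$.
\end{lem}

\begin{proof}
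\emph{Closed double cosets.} Over $\bar F$ every closed double coset meets $A$, so it is $\varsigma$-stable. A generic one has stabilizer $S=Z_H(A)$.

The derived group of $Z_G(A)$ is $\SL_4$, and it lies in $H$. The group $S$ is generated by it and by $\ker\beta_1\cap\ker\beta_2$. The latter is a torus, because $\beta_1$ and $\beta_2$ span a saturated sublattice of the root lattice. So $S$ is connected and $\pi_1(S)\simeq\BZ$. The cocharacter $\omega_3^\vee-\omega_5^\vee$ is killed by $\beta_1$ and $\beta_2$, and it pairs to $1$ with $3\omega_1$. Hence $\pi_1(S)\to\pi_1(H)$ is an isomorphism.

By \cite[Theorem 1.2]{kot}, the map $H^1(F,S)\to H^1(F,H)$ is injective for the stabilizer $S$ of any generic rational point. So the rational points of a generic geometric double coset form a single rational double coset, which is therefore $\varsigma$-stable. Generic points are dense, and distinct closed rational orbits have disjoint invariant neighbourhoods \cite[\S2.3]{ag}. It follows that every closed rational double coset is $\varsigma$-stable.

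\emph{Descent.} Let $g$ lie in a closed double coset, and put $x=g\varsigma(g)$. The normal space at $g$ is the centralizer $\fp_x$ of $x$ in $\fp$, and the stabilizer of $g$ is $H_x$. By the above, some element $\varsigma_g$ of $(H(F)\times H(F))\varsigma$ fixes $g$. Over $\bar F$ we may take $g=a\in A$, and then $\varsigma$ acts on $\fp_x$ by $\Ad(a)$. So $\varsigma_g$ acts on $\fp_x$ through an element of $G_x(\bar F)$.

The group $\pi_0(G_x)$ has order $1$ or $3$, and the little Weyl group has order $8$. Thus $H_x$ and $\varsigma_g$ act trivially on the central part of $\fp_x$. Let $\fp'$ be its semisimple part. Call a distribution on $\fp'$ \emph{odd} if it is fixed by $H_x(F)$ and negated by $\varsigma_g$. By generalized Harish-Chandra descent \cite[Corollary 3.2.2]{ag}, it suffices to prove the following for each $x$: if all odd distributions are supported on the nilpotent cone, then they all vanish.

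This is clear if $\fp'=0$. It is also clear if $x=1$, since we may then take $g=1$, and $\varsigma$ acts trivially on $\fp$. The restricted root system consists of $\pm e_i$, $\pm e_1\pm e_2$ and $\pm2e_i$, with multiplicities $8$, $6$ and $1$. Listing the roots that are trivial on $x$, we find that in the other cases $\fp'$ is the tangent space of one of the pairs
$$\SL_6/\GL_5,\qquad\SO_8/\SO_7,\qquad\SL_2/\SO_2,\qquad\SO_{10}/(\SO_2\times\SO_8),$$
or of the product of the first and the third.

In the first two cases, $\varsigma_g$ preserves every geometric orbit of $\SL_5$, respectively $\Spin_7$, on $\fp'$. Indeed, it acts through $\GL_5$ in the first case, and it preserves the quadratic form in the second. The stabilizers in $\SL_5$ and $\Spin_7$ are connected, with simply connected semisimple Levi quotients. So the rational points of each geometric orbit form one rational orbit. Hence there are no non-zero odd distributions.

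In the remaining cases $\fp'=\fp_1\oplus\fp_2$, where $\fp_2$ is of the third or fourth kind. The partial Fourier transform along $\fp_2$ preserves odd distributions. Pairing with test functions on $\fp_1$, we are reduced to showing that an invariant distribution on $\fp_2$ vanishes if it and its Fourier transform are supported on the nilpotent cone. By \cite[Proposition 7.3.7]{ag} this holds provided that
$$\tr(\ad(h)\,|\,\fh_{2,e})\neq\dim\fp_2$$
for every nilpotent $e\in\fp_2$. Here $\fh_{2,e}$ is the centralizer of $e$ in the fixed algebra $\fh_2$ of this factor, and $h\in\fh_2$ is the neutral element of an $\mathfrak{sl}_2$-triple through $e$.

For $\SL_2/\SO_2$ the trace is $0$ and the dimension is $2$. For $\SO_{10}/(\SO_2\times\SO_8)$ the dimension is $16$. Nilpotent elements correspond to signed Young diagrams with two minus signs. The trace is the sum of the highest weights of the summands of $\wedge^2\std$ whose highest vector is $\theta$-fixed. We find
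$$\begin{array}{c|cccccc}
\text{rows of length}>1&\text{none}&(+-),(-+)&(-+-)&(+-+)&(+-+)^2&(+-+-+)\\ \hline
\text{trace}&0&6&0&12&20&20
\end{array}$$
None of these equals $16$. This proves the lemma, and completes the proof of Proposition \ref{prop:selfdual}.
\end{proof}

\begin{thebibliography}{ALMSY}
\bibitem[AG]{ag} A. Aizenbud and D. Gourevitch, \emph{Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem}, Duke Math. J. 149 (2009).
\bibitem[ALMSY]{almsy} U. K. Anandavardhanan, H. Lu, N. Matringe, V. S\'echerre and C. Yang, \emph{The sign of linear periods}, preprint (2024).
\bibitem[BZSV]{bzsv} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[BK]{bk} Y. Benoist and T. Kobayashi, \emph{Tempered homogeneous spaces III}, J. Lie Theory 31 (2021).
\bibitem[BZ]{bz} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
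\bibitem[BFN]{bfn} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Ring objects in the equivariant derived Satake category from Coulomb branches}, Adv. Theor. Math. Phys. 23 (2019).
\bibitem[CH]{ch} Q. Chen and J. Huang, \emph{Classification of $\GL_1(D)\times\GL_{n-1}(D)$-distinguished representations}, arXiv:2611.19149.
\bibitem[CF]{cf} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals I, II}, arXiv:2609.16381 and 2609.16387.
\bibitem[Dag]{dag} S. Dagan, \emph{Lusztig families of distinguished representations for symmetric spaces}, arXiv:2611.35825.
\bibitem[DS]{ds} P. Dagar and H. Sharma, \emph{On representations of $\GL_n(D)$ admitting a generalized linear period}, arXiv:2609.34307.
\bibitem[FS]{fs} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Fli]{fli} Y. Flicker, \emph{On distinguished representations}, J. Reine Angew. Math. 418 (1991).
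\bibitem[GN]{gn} D. Gaitsgory and D. Nadler, \emph{Spherical varieties and Langlands duality}, Mosc. Math. J. 10 (2010).
\bibitem[GMM]{gmm} M. Gurevich, J.-J. Ma and A. Mitra, \emph{On two questions concerning representations distinguished by the Galois involution}, Forum Math. 30 (2018).
\bibitem[HKW]{hkw} D. Hansen, T. Kaletha and J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[JR]{jr} H. Jacquet and S. Rallis, \emph{Uniqueness of linear periods}, Compositio Math. 102 (1996).
\bibitem[Kap]{kap} G. Kapon, \emph{Distinguished representations with respect to symmetric subgroups of $GL_n(\mathbb F_q)$}, arXiv:2505.09797.
\bibitem[Kot]{kot} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).
\bibitem[Laf]{laf} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
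\bibitem[LZ]{lz} V. Lafforgue and X. Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.
\bibitem[LXY]{lxy} Y. Li, J. Xiao and J. Yu, \emph{Regularity and the Gelfand property for complex symmetric pairs}, arXiv:2608.18928.
\bibitem[Lu1]{lun1} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem[Lu2]{lun2} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).
\bibitem[MS]{ms} A. M\'inguez and V. S\'echerre, \emph{Repr\'esentations banales de $\GL_m(D)$}, Compos. Math. 149 (2013).
\bibitem[MVW]{mvw} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.
\bibitem[Off]{off} O. Offen, \emph{On parabolic induction associated with a $p$-adic symmetric space}, J. Number Theory 170 (2017).
\bibitem[Pr1]{pra1} D. Prasad, \emph{A `relative' local Langlands correspondence}, arXiv:1512.04347.
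\bibitem[Pr2]{pra2} D. Prasad, \emph{Generalizing the MVW involution, and the contragredient}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem[RV]{rv} A. Roche and C. R. Vinroot, \emph{Dualizing involutions for classical and similitude groups over local non-archimedean fields}, J. Lie Theory 27 (2017).
\bibitem[SV]{sv} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[Sch]{sch} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[SS]{ss} V. S\'echerre and S. Stevens, \emph{Repr\'esentations lisses de $\GL_m(D)$, IV}, J. Inst. Math. Jussieu 7 (2008).
\bibitem[Tad]{tad} M. Tadi\'c, \emph{Induced representations of $GL(n,A)$ for $p$-adic division algebras $A$}, J. Reine Angew. Math. 405 (1990).
\bibitem[TL]{tl} Y. Takaya and M. Lin, \emph{Categorification of local relative Langlands duality}, arXiv:2601.02258.
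\bibitem[Vin]{vin} E. B. Vinberg, \emph{On invariants of a set of matrices}, J. Lie Theory 6 (1996).
\bibitem[Zha]{zha} C. Zhang, \emph{Distinguished regular supercuspidal representations}, Math. Ann. 376 (2020).
\end{thebibliography}

\end{document}
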